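\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ha}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\I}{\mathcal I}
\newcommand{\W}{\mathcal W}
\newcommand{\B}{\mathcal B}
\newcommand{\e}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\Cf}{C_\varphi}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{Step #1.}}

\begin{document}

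\title[Cusp formation by surface diffusion with elasticity]{Cusp formation for the surface diffusion flow with elasticity in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the planar surface diffusion flow with elasticity can turn a smooth void into a crack in finite time. For an open class of smooth, strongly elliptic surface energies with a pronounced cleavage direction, we construct solutions that remain embedded and develop two cusps. At the cusps the energy release rate equals the Griffith threshold. Curvature and stress blow up faster than any power of the remaining time, and the singularity persists under symmetric perturbations of the initial set.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A stressed solid can lower its energy by moving atoms along its free surface. Asaro and Tiller \cite{AT} and Grinfeld \cite{Gr} showed that this destabilizes a flat surface. Much of the interest in the instability comes from its expected outcome: matter leaves the regions of high stress, these regions become sharper, and after a finite time the surface has a \emph{cusp}. A body without defects would then create a crack by diffusion alone. Cusps have been observed in strained films \cite{Jes}. Their formation, and its relation with the Griffith theory of fracture, have been studied by numerical and formal methods for free surfaces \cite{CG,YS,SM,XE} and for voids \cite{SW,WS}. Their appearance in finite time is generally accepted in the physical literature, see for instance \cite{LPPZ}, but we are not aware of any proof.

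In the standard model, a void $F$ in a planar body $\Om$ has the free energy
\beq\label{energy}
J(F):=\int_{\pa F}\vphi(\nu_F)\,d\Ha^1+\int_{\Om\setminus F}Q(E(u_F))\,dx .
\eeq
Here $\vphi$ is the surface energy density, $\nu_F$ is the outer normal, $Q(A)=\frac12\C A:A$ is the elastic energy density, $E(u)$ is the symmetric gradient, and $u_F$ is the elastic equilibrium with a prescribed displacement $w_0$ on $\pa\Om$. The void moves with normal velocity
\beq\label{flow}
V_t=\pa_{\sigma\sigma}R_t\quad\text{on }\pa F_t,\qquad R_t:=g(\nu_t)k_t-Q(E(u_{F_t})).
\eeq
In this equation $\pa_\sigma$ is the arclength derivative, $k_t$ is the curvature, and $g(\nu):=D^2\vphi(\nu)\tau\cdot\tau$, with $\tau$ a unit vector orthogonal to $\nu$. The function $R_t$ is the \emph{chemical potential}. The equation is parabolic if $\vphi$ is strongly elliptic, that is, if $g>0$.

The minimizers of \eqref{energy} and of related functionals are studied in \cite{CL,FFLM,FFLMi}. For the evolution, short-time existence was first obtained with a curvature regularization \cite{FFLM2}. Fusco, Julin and Morini \cite{FJM} proved that \eqref{flow} itself has a unique smooth solution for a short time, and that strictly stable stationary sets are exponentially stable. The three-dimensional case is treated in \cite{FJM3}, and a construction by minimizing movements is given in \cite{Ku}. All these results concern the regular regime. Without elasticity, Giga and Ito \cite{GI} showed that a curve may touch itself while remaining smooth. Recently Wheeler \cite{Wh} constructed self-similar neck pinches for surfaces in $\R^3$. Neither mechanism involves stress.

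In this paper we prove that \eqref{flow} does create cracks. We consider an isotropic elastic material and a body which is symmetric with respect to both coordinate axes and contains the origin. The surface energy is smooth, strongly elliptic, has the same symmetries, and satisfies
\beq\label{H}
g(\nu)\ \geq\ \Lambda\,\min\Bigl\{\vphi(e_2),\ \frac{|\pa_2\vphi(\nu)|}{\nu_1^2}\Bigr\}\qquad\text{for all }\nu\in\mathbb S^1,
\eeq
where $\Lambda$ is a large constant depending only on $\Om$ and $\C$. Roughly speaking, the Wulff shape is a thin lens with rounded ends, so that the horizontal direction is a cleavage direction. Examples are given in Remark~\ref{rm:phi}. Our main result (Theorem~\ref{main}) provides a smooth, time-independent datum $w_0$ and smooth initial voids whose evolution has the following properties.
\begin{itemize}
\item The solution exists up to a finite time $T$ and converges to a set $F_T$ bounded by a Jordan curve with \emph{two quadratic cusps}. In particular there is no self-contact, even at time $T$.
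\item The cusps are \emph{crack tips in Griffith equilibrium}. The elastic energy in a disk of radius $r$ around a cusp is comparable to $r$, and the energy release rate is exactly $2\vphi(e_2)$.
\item The maximal curvature and the maximal stress are at least $\exp(c(T-t)^{-1/8})$. Thus the singularity is far from self-similar, since scaling would predict a curvature of order $(T-t)^{-1/4}$. Nevertheless, the chemical potential stays bounded in $H^1$.
\end{itemize}
These properties hold for an open set of symmetric initial data.

Let us describe the mechanism and the proof. Our voids have thickness of order $\e$ and are close to a straight crack in stable Griffith equilibrium. Seen from far away, each tip is a wedge with a small opening angle, held in place by the elastic field. On smaller and smaller scales the wedge opens slowly, until it becomes a smooth arc. As $\e\to0$ the rescaled thickness solves a linear fourth order equation, whose solutions may reach zero opening angle in finite time. We show that at that moment the smooth core of the tip disappears.

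This requires estimates that do not depend on the curvature of the tip, and there are three of them.
\begin{enumerate}
\item Near a slowly opening wedge, the stress on each scale is controlled by the $J$-integral of Eshelby and Rice \cite{Es,Ri} on that scale (Proposition~\ref{prop:J}). In turn, the $J$-integral is determined by the slope of the boundary, through the balance of configurational forces.
\item Under \eqref{H} it follows that the second variation of the energy is coercive, however sharp the tip is (Proposition~\ref{prop:coercive}). Consequently $\int(\pa_\sigma R_t)^2$ decreases up to the singular time.
\item The elastic energy density on the faces of a thin wedge is superlinear in the opening angle (Proposition~\ref{prop:thin}). This prevents the faces from touching behind the tip.
\end{enumerate}
The idea of controlling $\int(\pa_\sigma R_t)^2$ by the second variation is taken from \cite{AFJM,FJM}, where it is used near smooth stable sets. The exclusion of corners through the singular exponents of elasticity goes back to \cite{CL,FFLM}. The proof of (1) is a three-annulus argument in the spirit of \cite{Si}.

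The plan of the paper is the following. Section~\ref{sec:prel} introduces the class of voids and the boundary datum. Section~\ref{sec:elastic} contains the purely elastic estimates. In Section~\ref{sec:static} we study voids with small chemical potential and construct the initial sets. The main theorem is stated and proved in Section~\ref{sec:main}. Two auxiliary results of a classical nature are proved in the Appendix.

Two questions remain open. First, \eqref{H} excludes the isotropic surface energy, for which our perturbative treatment of the core of the tip does not apply. Second, our initial voids are thin, with smooth but sharp tips, and the load keeps the tips from advancing. We do not treat the accelerating grooves that simulations produce from an almost flat surface under uniform tension.

\section{Preliminary results}\label{sec:prel}

\subsection{Geometric preliminaries and notation}\label{sec:geom}
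A set or a scalar function is called \emph{symmetric} if it is invariant under the reflections in both coordinate axes. A vector field is symmetric if it commutes with them. We fix a symmetric, bounded, connected Lipschitz open set $\Om$ containing the origin. The flow is invariant under the scaling $(x,u,t)\mapsto(\rho x,\rho^{1/2}u,\rho^4t)$, so we may assume that $\overline B_3\subset\Om$. We take $\C A=2\mu A+\lambda(\operatorname{tr}A)I$, with $\mu>0$ and $\lambda+\mu>0$.

The density $\vphi\in C^\infty(\R^2\setminus\{0\})$ is positive, one-homogeneous and symmetric, and satisfies $g>0$ and \eqref{H}. Multiplying $\vphi$ by $c$ and $w_0$ by $\sqrt c$ only changes the unit of time, so we normalize $\vphi(e_2)=1$. For $\nu=(-\sin\theta,\cos\theta)$ we write $g(\theta)$ in place of $g(\nu)$, and we set $g_0:=g(0)$ and
\[
b(\theta):=\pa_2\vphi(\nu)=\int_\theta^{\pi/2}g(\vartheta)\sin\vartheta\,d\vartheta .
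\]
The function $b$ is even and strictly decreasing on $[0,\pi]$, with $b(0)=1$ and $b(\pi/2)=0$. Define $\theta_1\in(0,\pi/2)$ by $b(\theta_1)=\sin^2\theta_1$. Then \eqref{H} gives
\beq\label{H2}
g\geq\Lambda\quad\text{for }|\theta|\leq\theta_1,\qquad g\sin^2\theta\geq\Lambda b\quad\text{for }\theta_1\leq|\theta|\leq\pi .
\eeq
In particular $g\geq\Lambda b$ everywhere. Moreover $\Lambda(1-\cos\theta_1)\leq b(0)=1$, so that $\theta_1<1/20$ if $\Lambda$ is large.

\begin{remark}\label{rm:phi}
Every smooth, positive, symmetric $g$ comes from a unique symmetric $\vphi$, which solves $\vphi''+\vphi=g$ on $\mathbb S^1$. Take
\[
g(\nu)=\frac{\kappa\cosh(\kappa\nu_2)}{\sinh\kappa},\qquad\text{so that}\qquad b=\frac{\sinh(\kappa\nu_2)}{\sinh\kappa}.
\]
If $\nu_1^2\geq\Lambda/\kappa$, then \eqref{H} follows from $|b|\leq g/\kappa$. Otherwise $|\nu_2|\geq1-\Lambda/\kappa$ and $g\geq\kappa e^{-\Lambda}$. Hence \eqref{H} holds for $\kappa\geq\Lambda e^\Lambda$. For $\kappa\geq2\Lambda e^{2\Lambda}$ it also holds for all symmetric densities which are $C^2$-close to this one.
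\end{remark}

We describe a symmetric void by the inclination of the upper left quarter of its boundary, as a function of the arclength measured from the left tip.

\begin{definition}\label{def:K}
Let $0<a\leq1/100$. Consider $\ell>0$ and a locally Lipschitz function $\theta:(0,\ell]\to\R$, with $\theta(\ell)=0$, such that on $(0,\ell]$
\beq\label{class}
|\ell-1|\leq\sqrt a,\qquad -as\leq\theta(s)\leq\frac\pi2+a,\qquad s|\theta'(s)|\leq a,\qquad h(s):=\int_0^s\sin\theta>0 .
\eeq
The arc $z(s):=\bigl(-\int_s^\ell\cos\theta,\ h(s)\bigr)$, $0\leq s\leq\ell$, and its reflections bound a symmetric open set $F$. We denote by $\K_a$ the class of these sets. Convergence in $\K_a$ means convergence of $\ell$ and locally uniform convergence of $\theta(\ell\,\cdot)$ in $(0,1]$.
\end{definition}

The left tip is $p:=z(0)=(-L,0)$, and we write $r:=|x-p|$. Sets in $\K_a$ may be singular at the tips. Along the arc, $\nu=(-\sin\theta,\cos\theta)$ and $k=-\theta'$. Since $|\theta(\sigma)-\theta(s)|\leq a|\log(s/\sigma)|$, integration gives
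\beq\label{wedge}
|z(s)-p-s(\cos\theta(s),\sin\theta(s))|\leq as,\qquad 1-a^2\leq\frac d{ds}|z(s)-p|\leq1 .
\eeq
In particular the arc is simple. It meets the axes only at its endpoints, so $\pa F$ is a Jordan curve. We measure the thickness of $F$ by
\[
\delta:=\sup_{(0,\ell]}s^{1/4}|\theta(s)|\leq Ca .
\]
Then $h\leq\frac43\delta s^{3/4}$, $0\leq\ell-L\leq C\delta^2$, and $|F|\leq C\delta$. The left half of $F$ meets $\pa B_r(p)$ in a set of length at most $C\delta r^{3/4}$, on which $|x_2|\leq C\delta r^{3/4}$.

Set $\Om_F:=\Om\setminus\overline F$ and $\Sigma_L:=[-L,L]\times\{0\}$. The vectors $e_1$ and $z'$ form an angle at most $\pi/4+2a$ with $(1,1)$. Therefore the upper and the lower half of $B_2\setminus\overline F$ are Lipschitz domains, uniformly in $F$. It follows that Korn's inequality holds with a uniform constant for maps in $H^1(\Om_F;\R^2)$ vanishing on $\pa\Om$, see \cite{Ni}. It also follows that there are uniformly bounded extension operators from $H^1(\Om_F)$ to $H^1(\Om\setminus\Sigma_L)$.

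\emph{Constants.} Unless otherwise stated, $C$ and $c$ depend only on $\Om$ and $\C$, and \emph{not on $\vphi$}. Constants that also depend on $\vphi$ are denoted by $\Cf$ and $c_\vphi$. The parameters are chosen in the following order. First we fix $w_0$, then a small $a$, then a large $\Lambda$, all depending only on $\Om$ and $\C$. Then $\vphi$ is given, and finally $\e_0>0$ is taken small depending on $\vphi$.

\subsection{The energy functional}
Let $F$ be a smooth set, an element of $\K_a$, or a segment $\Sigma_L$. The equilibrium $u=u_F$ minimizes $\int_{\Om_F}Q(E(v))$ among the maps $v\in H^1(\Om_F;\R^2)$ equal to $w_0$ on $\pa\Om$. We denote the minimum by $\W(F)$ and abbreviate $Q(E(u_F))$ by $Q$. The datum $w_0$ will be symmetric, so $u_F$ is symmetric whenever $F$ is.

Given a Lipschitz field $X$ with compact support in $\Om$, let $F^t:=(Id+tX)(F)$. By a change of variables, $\W(F^t)$ is the minimum of
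\[
\tfrac12\mathfrak a_t(v,v):=\int_{\Om_F}Q\bigl(\operatorname{sym}(\nabla v\,(I+t\nabla X)^{-1})\bigr)\det(I+t\nabla X)\,dx .
\]
Hence the minimum and the minimizer are smooth in $t$. At $t=0$ the first derivative of $\W(F^t)$ is $\frac12\dot{\mathfrak a}_0(u,u)$, and the second derivative is
\beq\label{B}
\B_F(X,X):=\tfrac12\ddot{\mathfrak a}_0(u,u)+\min\bigl\{\mathfrak a_0(v,v)+2\dot{\mathfrak a}_0(u,v):\ v=0\text{ on }\pa\Om\bigr\}.
\eeq
The coefficients of $\dot{\mathfrak a}_0$ are linear in $\nabla X$, and those of $\ddot{\mathfrak a}_0$ are quadratic. Thus $\B_F$ is a quadratic form. By the uniform Korn inequality, for $F\in\K_a$ its bilinear form satisfies
\beq\label{Bbound}
|\B_F(X,Y)|\leq C\,\bigl\||\nabla X||\nabla u|\bigr\|_{L^2(\Om_F)}\,\bigl\||\nabla Y||\nabla u|\bigr\|_{L^2(\Om_F)} .
\eeq

Assume now that $F$ is smooth, and let $\tau$ be the counterclockwise rotation of $\nu$ by $\pi/2$. The first variation of $J$ is $R=R_F:=g(\nu)k-Q$, see \cite[Theorem~2.1]{FJM}. Let $\mathcal L\psi$ be the derivative of $R$ along a normal motion with velocity $\psi$. Then $\pa^2J(F)[\psi]:=\int_{\pa F}\psi\,\mathcal L\psi$ is the second variation considered in \cite{FJM}. We differentiate the identity
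\[
\frac d{dt}J(F^t)=\int_{\pa F}R_{F^t}(x+tX)\det(X,\tau+t\pa_\sigma X)\,d\Ha^1
\]
at $t=0$ and obtain, with $\psi=X\cdot\nu$,
\beq\label{second}
\int_{\pa F}g\,(\pa_\sigma X\cdot\nu)^2+\B_F(X,X)=\pa^2J(F)[\psi]+\int_{\pa F}\bigl(\psi\,(X\cdot\tau)\,\pa_\sigma R+R\det(X,\pa_\sigma X)\bigr).
\eeq
This holds for smooth $X$, and by approximation for Lipschitz $X$. Along a smooth solution of \eqref{flow} the area is constant and, see \cite[Proposition~4.3]{FJM},
\beq\label{dissipation}
\frac d{dt}\,\frac12\int_{\pa F_t}(\pa_\sigma R_t)^2=-\pa^2J(F_t)[V_t]-\frac12\int_{\pa F_t}k_t\,V_t\,(\pa_\sigma R_t)^2 .
\eeq

We use the local theory in the following form, which is derived from \cite{FJM} in the Appendix.

\begin{proposition}\label{prop:local}
For every smooth set $F_0\subset\subset\Om$ there is a unique maximal smooth solution $(F_t)_{t\in[0,T)}$ of \eqref{flow}. It is symmetric if $F_0$ and $w_0$ are. If $T<\infty$, it cannot happen that $\pa F_t$ converges in $C^1$ to an embedded curve in $\Om$ as $t\to T$ while $k_t$ stays bounded in $C^{0,1/2}$.
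\end{proposition}

\subsection{The Airy function and the $J$-integral}
Let $F\in\K_a$ or $F=\Sigma_L$. The stress $S:=\C E(u)$, extended by zero to $F$, is divergence free in $B_3$. Hence there is $U\in H^2(B_3)$, vanishing with its gradient on $\overline F$, such that $S_{11}=\pa_{22}U$, $S_{22}=\pa_{11}U$ and $S_{12}=-\pa_{12}U$. The function $U$ is symmetric and biharmonic outside $\overline F$. On $\pa F$, away from the tips, $\nabla^2U=\Delta U\,\nu\otimes\nu$, and $Q$ is a fixed positive multiple of $(\Delta U)^2$. We set
\[
N(\rho):=\|\nabla^2U\|_{L^2(B_\rho(p))},\qquad \Xi:=2\pa_2U-x_2\Delta U .
\]
The function $\Xi$ is odd in $x_2$ and \emph{harmonic} in $B_3\setminus\overline F$.

After rescaling, $\pa F$ is uniformly $C^{1,1}$ in every dyadic annulus around $p$. By symmetry, the skew part of $\nabla u$ has zero mean on the part of such an annulus contained in $\Om_F$. Therefore Korn's inequality and the Schauder estimates for the traction problem give, for $\rho\leq1/4$,
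\beq\label{schauder}
\sup|\nabla u|+\rho^{3/4}[\nabla u]_{C^{0,3/4}}\leq C\rho^{-1}N(3\rho)
\eeq
in the upper half of $\Om_F\cap\{\rho\leq r\leq2\rho\}$. In the same way, $\nabla u$ is uniformly bounded in $C^{0,3/4}$ in the upper half of $B_{5/2}\setminus\overline F$, outside any fixed neighborhood of the tips. Testing the equation with a cut-off function times $u$ minus a constant, we also get
\beq\label{cacc}
N(\rho)\leq C\|\nabla^2U\|_{L^2(B_{2\rho}(p)\setminus B_\rho(p))}.
\eeq

The field $P:=S\,\pa_1u-Q\,e_1$ is divergence free in $\Om_F$. It is tangent to the horizontal axis by symmetry, and $P\cdot\nu=Q\sin\theta$ on the arc $z$. We denote by $\I(s)$ its flux, directed away from $p$, through any arc in $\Om_F\cap\{x_2>0\}$ which joins the axis to the left of $p$ with $z(s)$. Thus $2\I$ is the $J$-integral, and
\beq\label{Iprime}
\I'(s)=Q(s)\sin\theta(s),
\eeq
where $Q(s)$ is the value of $Q$ at $z(s)$. The limit $2\I(0^+)$ is the \emph{energy release rate} of the tip. It vanishes if $\nabla u$ is bounded. For a segment, $\I$ is constant, and by Irwin's formula it is a positive multiple of the square of the coefficient of the $r^{-1/2}$ singularity of the stress \cite{Ir,Ri}.

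Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1/4]$ and $\chi=0$ on $[1/2,\infty)$, and set
\[
\zeta(x):=\chi(|x-e_1|)-\chi(|x+e_1|),\qquad Z:=\zeta e_1 .
\]
Note that $(Id+tZ)\Sigma_L=\Sigma_{L+t}$ for $L$ close to $1$ and $t$ small. The first variation of $\W$ along $Z$ is $-\int_{\Om_F}P\cdot\nabla\zeta$. By the coarea formula,
\beq\label{average}
\frac14\int_{\Om_F}P\cdot\nabla\zeta\,dx\quad\text{is an average of the values of $\I$ on $[1/8,3/4]$.}
\eeq

\subsection{The boundary datum}
We write $v_L:=u_{\Sigma_L}$ and $\W(L):=\W(\Sigma_L)$. The total energy of the crack $\Sigma_L$ is $4L+\W(L)$. We choose $w_0$ so that $L=1$ is a nondegenerate local minimum of this function and the stress vanishes on the faces of $\Sigma_1$.

For this we use the solutions of Westergaard \cite{We}. Identify $x$ with $x_1+ix_2$. For $j=1,3$ let $f=(x^2-L^2)^{j/2}$, with the branch which is holomorphic outside $\Sigma_L$ and positive on $(L,\infty)$, and set
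\[
2\mu\,v^{(j)}_L:=\Bigl(\frac{\mu}{\lambda+\mu}\re f-x_2\im f',\ \ \frac{\lambda+2\mu}{\lambda+\mu}\im f-x_2\re f'\Bigr).
\]
These are symmetric equilibria outside $\Sigma_L$, with stress
\beq\label{west}
S_{11}=\re f'-x_2\im f'',\qquad S_{22}=\re f'+x_2\im f'',\qquad S_{12}=-x_2\re f'' .
\eeq
The stress vanishes on both faces of $\Sigma_L$. Moreover $\pa_2U=x_2\re f'$ and $\Delta U=2\re f'$, so that $\Xi\equiv0$.

\begin{lemma}\label{lem:datum}
There are $A,B>0$ with the following property. If $\hat v_L:=A(v_L^{(1)}-Bv_L^{(3)})$ and $w_0:=\hat v_1|_{\pa\Om}$, then $\W'(1)=-4$ and $m_0:=\W''(1)>0$.
\end{lemma}

\begin{proof}
The elastic energy of $\Sigma_L$ is a quadratic form $\W_L(w,w)$ in the symmetric datum $w$. Its derivative in $L$ satisfies $\W_L'(w,w)=-4\I\leq0$. For $w=v_L^{(3)}$ the gradient is bounded, so $\I=0$. By the Cauchy--Schwarz inequality, $\W'_L(v_L^{(3)},w)=0$ for all $w$. Since $\pa_Lv_L^{(3)}=-3Lv_L^{(1)}$, differentiation gives $\W_1''(v_1^{(3)},w)=3\W_1'(v_1^{(1)},w)$. Set $q:=\W_1'(v_1^{(1)},v_1^{(1)})$, which is negative by Irwin's formula. Then
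\[
\W'(1)=A^2q,\qquad \W''(1)=A^2\bigl(\W_1''(v_1^{(1)},v_1^{(1)})-6Bq\bigr).
\]
It suffices to take $A^2=-4/q$ and $B$ large.
\end{proof}

From now on $w_0$ is this datum. In particular $v_1=\hat v_1$.

\section{Elastic estimates near the tips}\label{sec:elastic}

The surface energy plays no role in this section. We first compare a void with the straight crack that has the same tips.

\begin{lemma}\label{lem:compare}
For every $F\in\K_a$,
\begin{gather}
\|u_F-v_L\|_{H^1(\Om_F)}+\bigl|4(\I(\ell)-1)+m_0(\ell-1)\bigr|\leq C(\delta+|\ell-1|^2),\label{compare}\\
|\Xi|\leq C(\delta+|\ell-1|)\quad\text{on }\pa B_2 .\label{Xiout}
\end{gather}
If $F_n\to F$ in $\K_a$, then $Q_n(\ell_n\cdot)\to Q(\ell\,\cdot)$ and $\I_n(\ell_n\cdot)\to\I(\ell\,\cdot)$ locally uniformly in $(0,1]$.
\end{lemma}

\begin{proof}
Extend $v:=v_L-u_F$ from $\Om_F$ to $\Om\setminus\Sigma_L$. The equations for $u_F$ and $v_L$ give
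\[
\int_{\Om_F}\C E(v):E(v)=-\int_{F\setminus\Sigma_L}\C E(v_L):E(v),
\]
whence $\|v\|_{H^1(\Om_F)}\leq C\|E(v_L)\|_{L^2(F)}$. In the left half of $F$ we have $|E(\hat v_L)|\leq C|x_2|r^{-3/2}$. This follows from \eqref{west}, because $\re f'=0$ on $\Sigma_L$ and $|f''|\leq Cr^{-3/2}$. The difference $v_L-\hat v_L$ is an equilibrium with boundary datum of order $|L-1|$. By Lemma~\ref{lem:sector} with $\vartheta=0$ and by \eqref{schauder}, its gradient is at most $C|L-1|r^{-1/2}$ in the same region. Thus
\[
\|E(v_L)\|^2_{L^2(F)}\leq C\int_0^2\bigl(\delta^2r^{-3/2}+|L-1|^2r^{-1}\bigr)\delta r^{3/4}\,dr\leq C\delta(\delta^2+|L-1|^2).
\]
This bounds the first term in \eqref{compare}.

As a consequence, the integrals \eqref{average} for $F$ and for $\Sigma_L$ differ by at most $C(\delta+|\ell-1|^2)$. The first one is $\I(\ell)+O(\delta)$ by \eqref{Iprime}. The second one is $-\W'(L)/4=1-m_0(L-1)/4+O(|L-1|^2)$. This proves \eqref{compare}.

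Outside $B_{3/2}$ the $H^1$-norm of $v_L-v_1$ is at most $C|L-1|$. Since $\Xi\equiv0$ for $v_1$, interior estimates give $|\nabla\Xi|\leq C(\delta+|\ell-1|)$ on $\pa B_2$. As $\Xi$ is odd in $x_2$, \eqref{Xiout} follows.

Finally, let $F_n\to F$. The maps $u_{F_n}$ are bounded in $H^1$. Test functions vanishing near the tips are dense among all test functions on $\Om_F$. After extension across the two faces, they are admissible for $F_n$ when $n$ is large. Hence every weak limit of $u_{F_n}$ equals $u_F$, and the last assertion follows from the $C^{1,3/4}$-bounds away from the tips.
\end{proof}

On small scales the model is a sector. For $\vartheta\in[0,\pi/2]$ let $A_\vartheta:=\{\rho e^{i\phi}:\rho>0,\ \vartheta<\phi<2\pi-\vartheta\}$. Let $\mathcal S_\vartheta$ be the set of functions $\Psi\in H^2(B_1)$, with $\|\nabla^2\Psi\|_{L^2(B_1)}\leq1$, which are even in $x_2$, biharmonic in $A_\vartheta\cap B_1$, and vanish with their gradient outside $A_\vartheta$. If $\vartheta=0$, the last condition is meant in the sense of traces. We regard $\Psi$ as an Airy function and define $N_\Psi$ and $\I_\Psi$ as above, with $p=0$. Their behavior at the vertex is described in Lemma~\ref{lem:sector}.

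\begin{lemma}\label{lem:blowup}
Let $F_n\in\K_a$ and $r_n\leq1/2$, with $N_n(r_n)>0$. Assume that $\theta_n(r_n\cdot)\to\vartheta\in[0,\pi/2]$ locally uniformly in $(0,3/2]$. Then there is $\Psi\in\mathcal S_\vartheta$ such that, along a subsequence and locally uniformly for $\rho\in(0,1/4]$,
\[
\frac{N_n(\rho r_n)}{N_n(r_n)}\to N_\Psi(\rho),\qquad \frac{r_n\I_n(\rho r_n)}{N_n(r_n)^2}\to\I_\Psi(\rho).
\]
\end{lemma}

\begin{proof}
The functions $U_n(p_n+r_nx)/(r_nN_n(r_n))$ vanish with their gradient on a radius of $B_1$, so they are bounded in $H^2(B_1)$. By \eqref{schauder}, a subsequence converges in $C^2$ up to the boundary in the upper half of the rescaled solid, locally in $\overline B_{1/2}\setminus\{0\}$. The weak limit belongs to $\mathcal S_\vartheta$. By \eqref{cacc}, no energy concentrates at the origin.
\end{proof}

The next proposition is the first of the three estimates mentioned in the Introduction.

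\begin{proposition}\label{prop:J}
If $a$ is small enough, then for all $F\in\K_a$ and $s\in(0,\ell]$ we have $0<\I(s)\leq C$ and
\beq\label{stressJ}
|\nabla u(x)|^2\leq C\,\frac{\I(s)}s\qquad\text{for }x\in B_2\cap\Om_F\text{ with }x_1\leq0\text{ and }s/8\leq|x-p|\leq8s .
\eeq
In particular, $sQ(s)\leq C\I(s)$.
\end{proposition}

\begin{proof}
Let $\beta$, $\gamma$, $j$ be as in Lemma~\ref{lem:sector}, and extend $\gamma$ by constants outside $[0,\pi/2]$.

\step1 Suppose that $\Psi\in\mathcal S_\vartheta$ satisfies $N_\Psi(\eta)\geq\eta^{\gamma+\beta}$, where $\gamma=\gamma(\vartheta)$. If $\eta$ is small, the coefficient in Lemma~\ref{lem:sector} satisfies $c_\Psi\geq\eta^\beta/2$. Hence, for $\rho\leq\eta$,
\[
N_\Psi(\rho)=c_\Psi\rho^\gamma(1+O(\eta^\beta)),\qquad \I_\Psi(\rho)=c_\Psi^2\rho^{2\gamma-1}(j(\vartheta)+O(\eta^\beta)).
\]
We can therefore fix $\eta<1/24$ and $c_1>0$, independent of $\vartheta$ and $\Psi$, such that
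\[
N_\Psi(\eta^2)\geq2\eta^{\gamma+\beta}N_\Psi(\eta)\qquad\text{and}\qquad \I_\Psi\geq2c_1\ \text{ on }[\eta^2,\eta].
\]

\step2 Call $\rho\leq1/2$ a \emph{good radius} for $F$ if $N(\eta\rho)\geq\eta^{\gamma(\theta(\rho))+\beta}N(\rho)>0$. We claim that, if $a$ is small and $\rho$ is good, then $\eta\rho$ is good and
\beq\label{good}
\I(s)\geq c_1N(\rho)^2/\rho\qquad\text{for }s\in[\eta^2\rho,\eta\rho].
\eeq
Otherwise there are counterexamples $F_n\in\K_{a_n}$ with radii $\rho_n$, where $a_n\to0$. By \eqref{class}, a subsequence of $\theta_n(\rho_n\cdot)$ converges to a constant in $[0,\pi/2]$. Then Lemma~\ref{lem:blowup} and Step~1 give a contradiction.

\step3 For the crack $\Sigma_1$, the ratio $N(\rho)/\sqrt\rho$ has a positive limit as $\rho\to0$, by \eqref{west}. Since $\gamma(0)=1/2$, some small radius $\rho_0$ is good for $\Sigma_1$, with strict inequality. By \eqref{compare} and \eqref{Iprime}, if $a$ is small, then $\rho_0$ is good for every $F\in\K_a$, and $1/2\leq\I\leq2$ on $[\eta\rho_0,\ell]$. By Step~2, all radii $\eta^n\rho_0$ are good. Now \eqref{good} and \eqref{schauder} give $\I>0$ and \eqref{stressJ}. Finally, $\I'=Q\sin\theta\geq-asQ\geq-C\I$, so that $\I\leq C\I(\ell)\leq C$.
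\end{proof}

\begin{lemma}\label{lem:corner}
For every $\vartheta\in(0,\pi/2]$ there are $\omega,\beta'\in(0,1)$ with the following property. If $F\in\K_a$ and $|\theta-\vartheta|\leq\omega$ on $(0,s_0)$, then $\I(s)+sQ(s)\leq C(\vartheta,s_0)s^{\beta'}$ for all $s$.
\end{lemma}

\begin{proof}
Since $\gamma(\vartheta)>1/2$, Lemma~\ref{lem:sector} provides $\eta\leq1/4$ and $\beta'$ such that $N_\Psi(\eta)\leq\frac12\eta^{(1+\beta')/2}$ for all $\Psi\in\mathcal S_\vartheta$. By Lemma~\ref{lem:blowup}, if $\omega$ is small, then $N(\eta\rho)\leq\eta^{(1+\beta')/2}N(\rho)$ for all $\rho\leq s_0/3$. We iterate this inequality and use \eqref{schauder}.
\end{proof}

The singular part of the stress vanishes on the faces of a straight crack. We now show that it is small on the faces of a thin void.

\begin{proposition}\label{prop:thin}
Let $F\in\K_a$, $A_1,A_2\geq0$ and $A_3\geq\delta+|\ell-1|$. Assume that $h(\sigma)\leq A_1\sigma^{3/4}+A_2\sigma+A_3\sigma^2$ for all $\sigma\in(0,\ell]$. Given $s\in(0,\ell]$, set
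\[
d:=A_1s^{-1/4}+A_2+A_3s+\sup\{|\theta(\sigma)|:\ s/2\leq\sigma\leq\min\{2s,\ell\}\}.
\]
Then $sQ(s)\leq C(d^{3/2}+A_3^2s)$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:J} we may assume that $d\leq1/10$.

\step1 By the same proposition, $|\Xi|\leq Cr^{1/2}$ near $p$. On the arc $z$ we have $\Xi=-h\Delta U$, so that $|\Xi(z(\sigma))|\leq Ch(\sigma)\sigma^{-1/2}\leq C\delta$. Moreover $\Xi=0$ on the horizontal axis. By \eqref{Xiout} and the maximum principle, $|\Xi|\leq CA_3$ in $B_2\setminus\overline F$.

Let $y:=-i(x-p)$. In the upper half of $B_{1/2}(p)$ the harmonic functions $\re y^{1/4}$ and $\re y^{1/2}$ are comparable to $r^{1/4}$ and $r^{1/2}$, and $cr^{3/2}\leq\re(2y-y^{3/2})\leq3r$. Hence a multiple of
\[
A_1\re y^{1/4}+A_2\re y^{1/2}+A_3\re(2y-y^{3/2})
\]
dominates $|\Xi|$ on the boundary of the upper half of $B_{1/2}(p)\setminus\overline F$, and therefore inside. Together with the previous bound, this gives
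\beq\label{Xi}
|\Xi|\leq C(A_1r^{1/4}+A_2r^{1/2}+A_3r)\qquad\text{in }B_2\setminus\overline F .
\eeq

\step2 Divide lengths by $s$ and $U$ by $s^{3/2}$, and let $x$ be the point corresponding to $z(s)$. We work in the part of $B_{1/4}(x)$ above the arc, which is a $C^{1,1}$ supergraph. There $U$ is bounded in $C^{2,3/4}$, and $|\Xi|\leq C(d+A_3\sqrt s)$ by \eqref{Xi}. On the arc, $\Xi=-x_2\Delta U$ has $C^{0,3/4}$-norm at most $Cd$. Thus $\Xi$ is the sum of a harmonic function with $C^{0,3/4}$-norm at most $Cd$ and of a harmonic function vanishing on the arc. The boundary Lipschitz estimate for the latter yields
\[
|\Xi(x+de_2)-\Xi(x)|\leq Cd^{7/4}+Cd\,(d+A_3\sqrt s).
\]
On the other hand, $\pa_2U(x)=0$, $\pa_{22}U(x)=\Delta U(x)\cos^2\theta(s)$ and $x_2\leq d$. By Taylor's formula,
\[
\Xi(x+de_2)-\Xi(x)=d\,\Delta U(x)\bigl(2\cos^2\theta(s)-1\bigr)+O(d^{7/4}).
\]
Hence $|\Delta U(x)|\leq C(d^{3/4}+A_3\sqrt s)$. Scaling back, we obtain the assertion.
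\end{proof}

\begin{lemma}\label{lem:Z}
If $a$ is small enough, then $\B_F(Z,Z)\geq m_0/2$ for all $F\in\K_a$.
\end{lemma}

\begin{proof}
Let $F_n\in\K_{a_n}$ with $a_n\to0$. By \eqref{compare}, the gradients $\nabla u_{F_n}$, extended by zero, converge to $\nabla v_1$ in $L^2(\Om)$. The minimizers in \eqref{B} are bounded in $H^1(\Om_{F_n})$. Along a subsequence, their gradients, extended by zero, converge weakly to the gradient of a map in $H^1(\Om\setminus\Sigma_1)$ vanishing on $\pa\Om$. By lower semicontinuity, $\liminf\B_{F_n}(Z,Z)\geq\B_{\Sigma_1}(Z,Z)=m_0$.
\end{proof}

We now fix $a$ and write $\K:=\K_a$. Besides the above results, we require the following two consequences of \eqref{compare}, which hold for small $a$ because $\delta\leq Ca$:
\begin{gather}
|\ell-1|\leq C(\delta+|\I(\ell)-1|),\label{length}\\
\pm(\I(\ell)-1)\leq-m_0\sqrt a/8\qquad\text{if }\ell=1\pm\sqrt a .\label{sign}
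\end{gather}

\section{Voids with small chemical potential}\label{sec:static}

For $F\in\K$ the chemical potential $R=-g(\theta)\theta'-Q$ is defined almost everywhere on $(0,\ell)$. We set
\[
\|R\|:=\|R\|_{L^\infty(0,\ell)}+\|R'\|_{L^2(0,\ell)} .
\]

\begin{definition}
A set $F\in\K$ is \emph{$\e$-balanced} if $|R|\leq\e$ and
\beq\label{balance}
\I(s)=b(\theta(s))-\int_0^sR\sin\theta\qquad\text{for all }s\in(0,\ell].
\eeq
\end{definition}

By \eqref{Iprime}, the two sides of \eqref{balance} always differ by a constant, which is the configurational force concentrated at the tip. For a smooth set both sides vanish at $s=0$. Hence \emph{every smooth $F\in\K$ with $|R|\leq\e$ is $\e$-balanced}. Throughout this section $\e\leq\e_0$.

Let $F$ be $\e$-balanced. Since $Q\geq0$, the arc is almost concave:
\beq\label{concave}
\theta'\leq\Cf\e .
\eeq
In particular the limit $\theta(0^+)$ exists. It lies in $[0,\pi/2]$, by \eqref{class} and because $b(\theta(0^+))=\I(0^+)\geq0$. Moreover $\I\leq b(\theta)+2\e$. If $\e_0$ is small, \eqref{H2} then gives
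\beq\label{small}
\I\leq\frac2\Lambda\,g(\theta)\quad\text{everywhere},\qquad \I\leq\frac2\Lambda\,g(\theta)\sin^2\theta\quad\text{where }|\theta|\geq\theta_1 .
\eeq

\begin{lemma}\label{lem:apriori}
If $F$ is $\e$-balanced, then
\[
s|\theta'|\leq a/2,\qquad \delta+|\ell-1|\leq\Cf\e,\qquad Q(s)\leq\Cf\,\e^{3/2}s^{-11/8}.
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:J} and \eqref{small}, $s|\theta'|\leq C/\Lambda+\Cf\e\leq a/2$. By \eqref{balance} at $s=\ell$ and by \eqref{length}, $|\ell-1|\leq C(\delta+\e)$. We apply Proposition~\ref{prop:thin} with $A_1=\frac43\delta$, $A_2=0$ and $A_3=C(\delta+\e)$. Since also $sQ\leq C$, we get
\beq\label{Qrough}
sQ\leq C\min\bigl\{1,\bigl((\delta+\e)s^{-1/4}\bigr)^{3/2}\bigr\}\leq C(\delta+\e)s^{-1/4}.
\eeq
Where $|\theta|\leq\theta_1$ we have $g\geq\Lambda$. Where $|\theta|\geq\theta_1$ we have $sQ/g\leq C|\theta|/\Lambda$ by \eqref{small}. In both cases
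\[
|\theta'|\leq\frac C\Lambda(\delta+\e)s^{-5/4}+\Cf\e .
\]
Integrating from $s$ to $\ell$, we find $\delta\leq C\delta/\Lambda+\Cf\e$. For large $\Lambda$ this gives $\delta\leq\Cf\e$. The last estimate then follows from \eqref{Qrough}.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $\e_n\to0$, and let $F_n$ be $M\e_n$-balanced sets with $\|R_n\|\leq M\e_n$. Along a subsequence,
\[
\e_n^{-1}h_n(\ell_n\cdot)\to H\ \text{ uniformly},\qquad \e_n^{-1}R_n(\ell_n\cdot)\to-g_0H''\ \text{ uniformly and weakly in }H^1(0,1),
\]
where $H\in H^3(0,1)$, $H\geq0$ and $H(0)=H'(1)=0$. Moreover, if $\e_0$ is small, every $\e_0$-balanced set satisfies
\beq\label{mean}
\|R\|\leq\Cf\bigl(|F|+\|R'\|_{L^2(0,\ell)}\bigr).
\eeq
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:apriori}, $\ell_n\to1$, $|\theta_n|/\e_n\leq\Cf Ms^{-1/4}$, and $Q_n/\e_n\to0$ uniformly away from $s=0$. The first assertion follows by passing to the limit in $h_n'=\sin\theta_n$ and $-g(\theta_n)\theta_n'=R_n+Q_n$.

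If \eqref{mean} fails for all choices of $\e_0$ and $\Cf$, there is a sequence with $\e_n:=\|R_n\|\to0$ and $|F_n|+\|R_n'\|_{L^2}=o(\e_n)$. In the limit $H''$ is a nonzero constant, while $H\geq0$ and $\int H=0$. This is impossible.
\end{proof}

The tip of a balanced set is either regular or a cusp.

\begin{lemma}\label{lem:tip}
If $F$ is $\e$-balanced, then $\theta(0^+)\in\{0,\pi/2\}$. There is $\omega>0$ such that, if $|\theta-\pi/2|\leq\omega$ on $(0,s_0)$, then $\|k\|_{C^{0,1/2}(\pa F)}\leq C(\vphi,s_0)(1+\|R\|)$. If in addition $R$ is a smooth function of the arclength on $\pa F$, then $F$ is smooth.
\end{lemma}

\begin{proof}
If $\theta(0^+)>0$, Lemma~\ref{lem:corner} gives $b(\theta(0^+))=\I(0^+)=0$, that is, $\theta(0^+)=\pi/2$. Let $\omega$ be given by the same lemma for $\vartheta=\pi/2$. Under the stated assumption, $|\theta'|\leq C(\vphi,s_0)s^{\beta'-1}$, so $\pa F$ is of class $C^{1,\beta'}$ across the tips. By the Schauder estimates $Q$ is bounded. Hence $\pa F$ is of class $C^{1,1}$, and then $Q\in C^{0,3/4}$. The bound on $k=(R+Q)/g$ follows. If $R$ is smooth, the argument can be iterated, because $Q\in C^{m-1,\alpha}$ whenever $\pa F\in C^{m,\alpha}$.
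\end{proof}

The next lemma will rule out a contact between the two faces near the tip.

\begin{lemma}\label{lem:contact}
Let $F$ be smooth and $\e$-balanced. Let $\bar s$ be the largest number in $(0,1/5]$ such that $\theta>0$ and $-s\theta'<\theta/4$ on $(0,\bar s)$. There is $C_1$, depending on $\vphi$, such that on $(0,\bar s]$
\beq\label{super}
sQ\leq C\theta^{3/2}+C_1\e^{3/2}s,\qquad -s\theta'\leq\tfrac1{10}\theta^{3/2}+\Cf\,s\,(R+C_1\e^{3/2})^+ .
\eeq
If $\bar s<1/5$, then
\beq\label{degenerate}
R(\bar s)\geq-C_1\e^{3/2}\qquad\text{and}\qquad h(s)\leq\Cf\e s^2\quad\text{for all }s\geq\bar s .
\eeq
In any case, $\theta(s)\geq-\Cf\e s$ on $(0,\ell]$.
\end{lemma}

\begin{proof}
We first observe that
\beq\label{below}
\theta(\sigma)\geq-2h(\sigma)/\sigma-\Cf\e\sigma\qquad\text{for }\sigma\leq\ell/2 .
\eeq
Indeed, by \eqref{concave}, on $[\sigma,2\sigma]$ we have $\theta\leq\theta(\sigma)+\Cf\e\sigma=:-m$. If $m>0$, then $0<h(2\sigma)\leq h(\sigma)-\sigma m/2$.

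Fix $s\leq\bar s$. The function $\sigma^{1/4}\theta(\sigma)$ is increasing on $(0,s]$. Hence $\theta(s)>0$, and $\theta(\sigma)\leq\theta(s)(s/\sigma)^{1/4}$ for $\sigma\leq s$. For $\sigma\geq s$ we have $\theta(\sigma)\leq\theta(s)+\Cf\e\sigma$. Therefore
\beq\label{hbound}
h(\sigma)\leq\tfrac43\theta(s)s^{1/4}\sigma^{3/4}+\theta(s)\sigma+\Cf\e\sigma^2\qquad\text{for all }\sigma .
\eeq
By \eqref{below} and Lemma~\ref{lem:apriori}, Proposition~\ref{prop:thin} applies with $A_3=\Cf\e$ and $d\leq C\theta(s)+\Cf\e s$. This proves the first inequality in \eqref{super}.

Recall that $-s\theta'=s(R+Q)/g$. If $\theta(s)\leq\theta_1$, the second inequality follows from the first, since $g\geq\Lambda$ and $\Lambda$ is large. If $\theta(s)\geq\theta_1$, then \eqref{small} gives $-s\theta'\leq C\theta^2/\Lambda+\Cf\e\leq\frac1{10}\theta^{3/2}$.

Assume that $\bar s<1/5$. Then $-\bar s\theta'(\bar s)=\theta(\bar s)/4$. Since $\frac1{10}\theta^{3/2}\leq\theta/6$, from \eqref{super} we get
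\[
0<\theta(\bar s)\leq\Cf\,\bar s\,\bigl(R(\bar s)+C_1\e^{3/2}\bigr)^+\leq\Cf\e\bar s .
\]
Together with \eqref{hbound}, this proves \eqref{degenerate}. The last assertion is trivial for $s\leq\bar s$. It follows from \eqref{degenerate} and \eqref{below} for $\bar s<s\leq1/5$, and from Lemma~\ref{lem:apriori} for $s\geq1/5$.
\end{proof}

\begin{remark}\label{rm:open}
By \eqref{concave} and Lemmas~\ref{lem:apriori} and~\ref{lem:contact}, a smooth $\e_0$-balanced set satisfies \eqref{class} with $a/2$ in place of $a$. Hence all smooth symmetric sets which are sufficiently $C^2$-close to it belong to $\K$.
\end{remark}

We come to the coercivity of the second variation. The point is that the constant does not depend on the curvature of the tips.

\begin{proposition}\label{prop:coercive}
Let $F\in\K$ be smooth, with $\|R\|\leq\e\leq\e_0$. Then, for every smooth symmetric function $\psi$ on $\pa F$,
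\[
\pa^2J(F)[\psi]\geq c_\vphi\|\psi\|^2_{L^\infty(\pa F)} .
\]
\end{proposition}

\begin{proof}
We apply \eqref{second} to a suitable symmetric field $X$ with $X\cdot\nu=\psi$.

\step1 \emph{(The field on the boundary)} Let $s_1$ be the first point where $\theta=\theta_1$. By Lemma~\ref{lem:apriori}, $s_1\leq\Cf\e^4$, and $Z=-e_1$ on $z([0,s_1])$. By \eqref{concave}, on $[s_1,\ell]$ we have $-\Cf\e\leq\theta\leq\theta_1+\Cf\e$. Thus $g\geq\Lambda/2$ and $|\theta|\leq1/10$ on this interval. Set $m:=\psi(s_1)/\sin\theta_1$ and
\[
y_1:=\Bigl(m-\frac\psi{\sin\theta}\Bigr)\mathbf 1_{[0,s_1]},\qquad y_2:=\frac{\psi-mZ\cdot\nu}{\cos\theta}\,\mathbf 1_{[s_1,\ell]} .
\]
Both functions vanish at $s_1$, so they are Lipschitz. With $Y:=(y_1,y_2)$, the field $X:=mZ+Y$ satisfies $X\cdot\nu=\psi$ on the arc. Let
\[
D:=\int_0^\ell g\,(Y'\cdot\nu)^2=\int_0^{s_1}g\sin^2\theta\,(y_1')^2+\int_{s_1}^\ell g\cos^2\theta\,(y_2')^2 .
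\]

\step2 \emph{(Extension)} We define $Y=(Y_1,Y_2)$ in the upper left quarter of $\Om_F$ and extend it by symmetry. Its values inside $F$ play no role. Let $Y_1:=y_1(s)$ on the circle centered at $p$ through $z(s)$, for $s\leq s_1$, and $Y_1:=0$ elsewhere. By \eqref{wedge}, \eqref{stressJ} and \eqref{small},
\[
\int_{\Om_F}|\nabla Y_1|^2|\nabla u|^2\leq C\int_0^{s_1}(y_1')^2\,\I\leq\frac C\Lambda D .
\]
For $s\geq s_1$ let
\[
Y_2(z_1(s),x_2):=y_2(s)\,\chi\Bigl(\frac{x_2}{z_1(s)+L}\Bigr),
\]
and set $Y_2:=0$ for $x_1\leq z_1(s_1)$. By \eqref{wedge}, for $s\geq s_1$ we have $z_1(s)+L\geq0.9\,s$ and $h(s)\leq(z_1(s)+L)/4$. By \eqref{class}, $z_1(s)\leq z_1(s_1)$ for $s\leq s_1$. Hence $Y_2=y_2$ on the whole arc. On the support of $Y_2$ we have $|\nabla Y_2|\leq C(|y_2'|+|y_2|/s)$ and $|\nabla u|^2\leq C/s$. By Hardy's inequality,
\[
\int_{\Om_F}|\nabla Y_2|^2|\nabla u|^2\leq C\int_{s_1}^\ell\Bigl((y_2')^2+\frac{y_2^2}{s^2}\Bigr)\leq C\int_{s_1}^\ell(y_2')^2\leq\frac C\Lambda D .
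\]

\step3 \emph{(Conclusion)} By Lemma~\ref{lem:apriori}, $|\pa_\sigma Z\cdot\nu|\leq\Cf\e$. By Step~2, \eqref{Bbound} and Lemma~\ref{lem:Z}, the left-hand side of \eqref{second} is at least
\[
2D-\Cf\e^2m^2+\frac{m_0}2m^2-C|m|\sqrt{D/\Lambda}-\frac C\Lambda D\ \geq\ D+\frac{m_0}4m^2\ \geq\ c_\vphi\|X\|^2_{H^1(\pa F)},
\]
provided that $\Lambda$ is large and $\e_0$ is small. The last integral in \eqref{second} is bounded by $C\e\|X\|^2_{H^1(\pa F)}$. Since $\|\psi\|_{L^\infty}\leq C\|X\|_{H^1(\pa F)}$, the proof is complete.
\end{proof}

We close the section by constructing smooth sets with small chemical potential and prescribed outer shape.

\begin{proposition}\label{prop:data}
Let $H_0\in C^\infty([0,1])$ be positive on $(0,1]$, with $H_0(0)=H_0'(1)=0$ and $H_0'(0)>0$. There are $M>0$ and, for all small $\e$, smooth sets $F^\e\in\K$ such that
\beq\label{prepared}
\|R_{F^\e}\|\leq M\e,\qquad \e^{-1}h^\e(\ell^\e\cdot)\to H_0\quad\text{uniformly as }\e\to0 .
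\eeq
\end{proposition}

\begin{proof}
Choose smooth functions $\rho_\e$, constant near $0$ and near $1$, which converge to $-g_0H_0''$ in $H^1(0,1)$. We look for a set with chemical potential $R^*(s):=\e\rho_\e(s/\ell)/\ell$.

\step1 \emph{(A truncated problem)} Fix $\eta>0$ such that $H_0(\xi)\geq2\eta\xi$ on $[0,1]$. Let $\mathcal C$ be the set of pairs $(\ell,\vartheta)$, with $\vartheta$ locally Lipschitz on $(0,1]$, such that
\[
|\ell-1|\leq\sqrt a,\qquad\vartheta(1)=0,\qquad\xi|\vartheta'(\xi)|\leq a,\qquad\e(H_0'-\eta)\leq\vartheta\leq\frac\pi2+a .
\]
For small $\e$ this is a nonempty compact convex subset of $\R\times C^0_{\rm loc}((0,1])$. Each pair defines a set in $\K$ by $\theta(s):=\vartheta(s/\ell)$. Indeed, $H_0'-\eta$ is positive near $0$, and $\int_0^\xi\sin\vartheta\geq(\e\eta-O(\e^3))\xi$.

Given such a set, solve on $(0,1]$ the Cauchy problem
\[
-g(y)y'=\e\rho_\e(\xi)+\min\Bigl\{\ell\,Q(\ell\xi),\ \frac{a\,g(y)}{2\xi}\Bigr\},\qquad y(1)=0 .
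\]
Set $\tilde\vartheta:=\min\{y,\pi/2+a\}$. Let $\tilde\ell$ be the point of $[1-\sqrt a,1+\sqrt a]$ closest to $\ell+q$, where
\[
q:=\I(\ell)-1+\int_0^\ell R^*\sin\theta .
\]
For small $\e$ we have $\xi|y'|\leq a$. Since $Q\geq0$, we also have $\int_0^{y(\xi)}g\geq\e\int_\xi^1\rho_\e=\e g_0H_0'(\xi)+o(\e)$, whence $y\geq\e(H_0'-\eta)$. Thus $(\ell,\vartheta)\mapsto(\tilde\ell,\tilde\vartheta)$ maps $\mathcal C$ into itself. It is continuous by Lemma~\ref{lem:compare}, so it has a fixed point by the Schauder--Tychonoff theorem. By \eqref{sign}, at the fixed point $|\ell-1|<\sqrt a$, and therefore $q=0$.

\step2 \emph{(The truncations are inactive)} At any point $s$ where
\beq\label{balancestar}
\I(s)=b(\theta(s))-\int_0^sR^*\sin\theta ,
\eeq
Proposition~\ref{prop:J} and \eqref{H2} give $b(\theta)\geq-O(\e)$ and $sQ\leq Cg/\Lambda+O(\e)$. Hence $\theta\leq\pi/2+a/2$ and $sQ\leq ag/4$ at such a point. So in a neighborhood of $s$ both truncations are inactive and $R=R^*$. By \eqref{Iprime}, identity \eqref{balancestar} then holds in this neighborhood. The set where \eqref{balancestar} holds is thus open and closed in $(0,\ell]$. It contains $\ell$ because $q=0$, so it is the whole interval.

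We have obtained an $O(\e)$-balanced set with $R=R^*$ and $\theta(0^+)\geq\e(H_0'(0)-\eta)>0$. By Lemma~\ref{lem:tip} it is smooth. By Lemma~\ref{lem:linear}, every limit $H$ of the rescaled heights satisfies $H''=H_0''$ and $H(0)=H'(1)=0$. Hence $H=H_0$.
\end{proof}

\section{Formation of cusps}\label{sec:main}

The thickness of our voids will be described by the linear problem
\beq\label{lin}
\pa_tH=-g_0\,\pa_\xi^4H\quad\text{in }(0,1),\qquad H=\pa_\xi^3H=0\ \text{ at }\xi=0,\qquad \pa_\xi H=\pa_\xi^3H=0\ \text{ at }\xi=1 .
\eeq
We say that a smooth solution on $[0,1]\times[0,T_1]$ \emph{closes at time} $T_*\in(0,T_1)$ if
\beq\label{closing}
\begin{gathered}
H>0\ \text{ on }(0,1]\times[0,T_*],\qquad \pa_\xi^2H(0,T_*)>0,\\
\pa_\xi H(0,t)>0\ \text{ for }t<T_*,\qquad \pa_\xi H(0,t)<0\ \text{ for }t>T_* .
\end{gathered}
\eeq
Such solutions exist, see Remark~\ref{rm:closing}. The following is the main result of the paper.

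\begin{theorem}\label{main}
Let $\Om$ and $\C$ be as in Section~\ref{sec:geom}, and let $w_0$ be the datum of Lemma~\ref{lem:datum}. There is $\Lambda=\Lambda(\Om,\C)$ such that the following holds for every smooth, symmetric, strongly elliptic $\vphi$ satisfying \eqref{H} and $\vphi(e_2)=1$.

Let $H$ be a solution of \eqref{lin} which closes at time $T_*$. Let $F_0^\e\in\K$ be smooth sets satisfying \eqref{prepared} with $H_0=H(\cdot,0)$, for instance those of Proposition~\ref{prop:data}. Then, for all small $\e$, the smooth solution of \eqref{flow} starting from $F_0^\e$ has a finite maximal time $T=T_\e$, and $T_\e\to T_*$ as $\e\to0$. Moreover there are $c,K>0$, depending on the solution, for which the following properties hold.
\begin{itemize}
\item[(i)] As $t\to T$, the sets $F_t$ converge in $\K$ to a set $F_T$. In particular, $\pa F_T$ is a Jordan curve. Near its left tip $p$, and symmetrically near the right one,
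\[
F_T=\{x:\ x_1>p_1,\ |x_2|<f(x_1-p_1)\},\qquad\text{where }\ cy^2\leq f(y)\leq Ky^2 .
\]
\item[(ii)] The energy release rate of each tip of $F_T$ equals $2\vphi(e_2)$, and for small $\rho$
\[
c\rho\leq\int_{B_\rho(p)\setminus F_T}Q(E(u_{F_T}))\,dx\leq K\rho .
\]
\item[(iii)] The chemical potential is bounded in $H^1(\pa F_t)$ for $t\in[0,T)$. For $t$ close to $T$,
\[
\min\Bigl\{\max_{\pa F_t}k_t,\ \max_{\pa F_t}Q(E(u_{F_t}))\Bigr\}\geq\exp\bigl(c\,(T-t)^{-1/8}\bigr).
\]
\end{itemize}
The same conclusions hold for all smooth symmetric initial sets in a $C^3$-neighborhood of $F_0^\e$.
\end{theorem}

\begin{remark}\label{rm:closing}
Take a smooth initial datum for \eqref{lin} which is positive on $(0,1]$, equal to $\xi^2+\xi^5$ near $0$, and constant near $1$. The problem is parabolic and the compatibility conditions of all orders hold. Hence the solution $H^*$ is smooth up to $t=0$, see \cite{So}. It satisfies $\pa_\xi H^*(0,0)=0$ and $\pa_t\pa_\xi H^*(0,0)=-120g_0$. Since $\xi(2-\xi)$ is stationary, $H:=H^*+\eta\,\xi(2-\xi)$ is also a solution. For small $\eta>0$, its slope at $\xi=0$ changes sign at a time $T_*\sim\eta/(60g_0)$. Up to this time, $\pa_\xi^2H\geq1$ in a fixed neighborhood of $0$, and $H>0$ outside it. Thus $H$ closes at time $T_*$.
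\end{remark}

We first show that the estimates of Section~\ref{sec:static} remain available as long as the solution exists.

\begin{lemma}\label{lem:invariant}
There is $\e_1>0$, depending on $\vphi$, with the following property. If $F_0\in\K$ is smooth and $\|R_0\|\leq\e\leq\e_1$, then on the whole maximal interval $[0,T)$
\beq\label{uniform}
F_t\in\K,\qquad\|R_t\|\leq\Cf\e,\qquad\int_0^T\|V_t\|^2_{L^\infty}\,dt\leq\Cf\e^2 .
\eeq
\end{lemma}

\begin{proof}
Let $[0,\bar t)$ be the maximal interval on which $F_t\in\K$ and $\|R_t\|<\e_0$. It is not empty by Remark~\ref{rm:open}. Set $D(t):=\int_{\pa F_t}(\pa_\sigma R_t)^2$. For $t<\bar t$ we have $\int|k_t|\leq C$, by \eqref{concave} and because $\int k_t=2\pi$. Since $\pa_\sigma R_t$ vanishes at the tips, $\|\pa_\sigma R_t\|^2_{L^\infty}\leq C\sqrt D\,\|V_t\|_{L^\infty}$. Hence \eqref{dissipation} and Proposition~\ref{prop:coercive} give, if $\e_0$ is small,
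\[
\tfrac12D'\leq-\bigl(c_\vphi-C\sqrt D\bigr)\|V_t\|^2_{L^\infty}\leq-\tfrac12c_\vphi\|V_t\|^2_{L^\infty} .
\]
Moreover $|F_t|=|F_0|\leq\Cf\e$ by Lemma~\ref{lem:apriori}. In view of \eqref{mean}, the estimates \eqref{uniform} hold on $[0,\bar t)$. We choose $\e_1$ so that $\Cf\e_1\leq\e_0/2$.

Suppose that $\bar t<T$. The first three conditions in \eqref{class} pass to the limit as $t\to\bar t$. The fourth one holds because $\pa F_{\bar t}$ is symmetric and embedded. Thus $F_{\bar t}\in\K$ and $\|R_{\bar t}\|\leq\e_0/2$. By Remark~\ref{rm:open}, this contradicts the maximality of $\bar t$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{main}}]
It is enough to show that every sequence $\e_n\to0$ has a subsequence along which the conclusions hold. Let $T_n$ be the maximal times. We may assume that $T_n':=\min\{T_n,T_1\}\to T_\infty$. By Lemma~\ref{lem:invariant}, all the sets $F^n_t$ belong to $\K$ and satisfy $\|R^n_t\|\leq K\e_n$. In Steps~1--3, the constants $K$ and $c$ depend on $\vphi$, $H$ and $M$, but not on $n$. The symbol $o(1)$ is uniform in time.

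\step1 \emph{(The linear limit)} Let $H_n(\xi,t):=\e_n^{-1}h^n_t(\ell^n_t\xi)$ and $\rho_n(\xi,t):=\e_n^{-1}R^n_t(\ell^n_t\xi)$. For $\phi\in C^\infty(\R)$, equation \eqref{flow} gives
\[
\frac d{dt}\,\frac14\int_{F^n_t}\phi(1-|x_1|)\,dx=-\int_0^{\ell}\phi'(1+z_1)\cos\theta\,R'\,ds .
\]
There are no boundary terms, since $R'=0$ at both ends of the arc by symmetry. We divide by $\e_n$ and use Lemma~\ref{lem:apriori}. For $t<t'<T_n'$ we obtain
\beq\label{weak}
\int_0^1\phi\,\bigl(H_n(\cdot,t')-H_n(\cdot,t)\bigr)\,d\xi=-\int_t^{t'}\!\!\int_0^1\phi'\,\pa_\xi\rho_n+o(1).
\eeq
The functions $H_n(\cdot,t)$ are bounded in $C^{0,3/4}([0,1])$, and by \eqref{weak} they are asymptotically equicontinuous in time. Hence, along a subsequence, there is a continuous function $\tilde H\geq0$ on $[0,1]\times[0,T_\infty]$ such that
\beq\label{conv}
H_n(\cdot,t_n)\to\tilde H(\cdot,t),\qquad\rho_n(\cdot,t_n)\to-g_0\pa_\xi^2\tilde H(\cdot,t)\qquad\text{whenever }t_n<T_n',\ t_n\to t .
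\eeq
The second limit comes from Lemma~\ref{lem:linear}; it is uniform and weak in $H^1$. By the same lemma, $\tilde H(\cdot,t)$ is bounded in $H^3(0,1)$ and $\tilde H(0,t)=\pa_\xi\tilde H(1,t)=0$.

Let $G(\xi,t):=\int_0^\xi(\tilde H-H)$. Passing to the limit in \eqref{weak}, we find $G(1,t)=0$ and $\pa_tG=-g_0\pa_\xi^4G\in L^\infty(0,T_\infty;L^2(0,1))$. Moreover $G=\pa_\xi G=0$ at $\xi=0$ and $\pa_\xi^2G=0$ at $\xi=1$. Therefore $\frac d{dt}\int G^2=-2g_0\int(\pa_\xi^2G)^2\leq0$. Since $G(\cdot,0)=0$, we conclude that $\tilde H=H$.

After the time $T_*$ the function $H$ takes negative values. Hence $T_\infty\leq T_*$. In particular, $T_n=T_n'$ is finite for large $n$.

\step2 \emph{(The limit curve is embedded)} We distinguish two cases. By \eqref{closing} and \eqref{conv} we can choose $s_*\in(0,1/5)$, independent of $n$, such that for large $n$ and $t$ close to $T_n$:
\begin{itemize}
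\item[(a)] if $T_\infty=T_*$, then $R^n_t\leq-c\,\e_n$ on $[0,s_*]$;
\item[(b)] if $T_\infty<T_*$, then $h^n_t(s_*)\geq K'\e_ns_*^2$, where the constant $K'$ can be prescribed as large as we wish.
\end{itemize}
In both cases $h^n_t\geq c\,\e_n$ on $[s_*,\ell^n_t]$. We fix a large $n$ and drop it from the notation. Either alternative is incompatible with \eqref{degenerate} if $\bar s<s_*$. Hence, for $t$ close to $T$,
\beq\label{upto}
\theta_t>0\ \text{ and \eqref{super} holds on }(0,s_*],\ \text{ with $K\e$ in place of $\e$.}
\eeq

By \eqref{uniform}, the parametrizations of $\pa F_t$ which move in the normal direction converge uniformly as $t\to T$, with an error at most $K\sqrt{T-t}$. By \eqref{class}, the pairs $(\ell_t,\theta_t)$ are precompact. Every limit pair gives the arclength parametrization of the same simple arc. So there is a unique limit $(\ell_T,\theta_T)$, and it satisfies \eqref{concave} and the first three conditions in \eqref{class}.

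We claim that $h_T>0$ on $(0,\ell_T]$. We know that $h_T>0$ on $[s_*,\ell_T]$ and $\theta_T\geq0$ on $(0,s_*]$. It thus suffices to show that $\theta_T$ does not vanish identically near $0$. In case (b) we even have $\theta_T(0^+)>0$, since otherwise \eqref{concave} would give $h_T(s_*)\leq K\e s_*^2$. In case (a), \eqref{upto} yields $g(\theta_t)\theta_t'=-R_t-Q\geq c\e/2-C\theta_t^{3/2}/s$. In the limit,
\beq\label{convex}
g(\theta_T)\theta_T'\geq\frac c2\,\e-C\,\frac{\theta_T^{3/2}}s\qquad\text{on }(0,s_*),
\eeq
so $\theta_T$ cannot vanish on an interval there. This proves the claim. Thus $(\ell_T,\theta_T)$ defines a set $F_T\in\K$, which is $K\e$-balanced by Lemma~\ref{lem:compare}.

\step3 \emph{(The tips are cusps)} By Lemma~\ref{lem:tip}, $\theta_T(0^+)\in\{0,\pi/2\}$. Suppose that $\theta_T(0^+)=\pi/2$. For $s<s_0$, \eqref{concave} gives
\[
\theta_t(s_0)-K\e s_0\leq\theta_t(s)\leq\pi/2+K\e s_0 .
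\]
If $s_0$ is small, it follows that $|\theta_t-\pi/2|\leq\omega$ on $(0,s_0)$ for all $t$ close to $T$. By Lemma~\ref{lem:tip}, $k_t$ is bounded in $C^{0,1/2}$. Then $\pa F_t$ converges in $C^1$ to the embedded curve $\pa F_T$, which contradicts Proposition~\ref{prop:local}.

Therefore $\theta_T(0^+)=0$. This excludes case (b), so $T_\infty=T_*$. By \eqref{concave}, $\theta_T\leq K\e s$. Then \eqref{convex} gives $c\e s\leq\theta_T(s)\leq K\e s$ on $(0,s_*)$, which proves (i).

By \eqref{balance}, $\I(0^+)=b(0)=\vphi(e_2)$ for the set $F_T$. The upper bound in (ii) follows from Proposition~\ref{prop:J}. The lower bound follows from $\I(s)\leq CN(3s)^2/s$, which is a consequence of \eqref{schauder}.

\step4 \emph{(The rate)} The bound on the chemical potential is contained in \eqref{uniform}. Let $t$ be close to $T$ and $s_t:=(T-t)^{1/4}$. The point $z_t(s_t)$ has distance at most $Ks_t^2$ from $\pa F_T$, and at most $Ks_t$ from the left tip of $F_T$. By (i), $h_t(s_t)\leq Ks_t^2$. On $(0,s_t)$ we have $\sin\theta_t\geq\theta_t/2\geq(\theta_t(s_t)-Ks_t)/2$. Hence $\theta_t(s_t)\leq Ks_t$.

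By (a) and \eqref{upto}, $-s\theta_t'\leq\frac1{10}\theta_t^{3/2}$ on $(0,s_t)$. Integration gives
\[
\theta_t(s)^{-1/2}\geq\theta_t(s_t)^{-1/2}-\tfrac1{20}\log(s_t/s)\qquad\text{for }s<s_t .
\]
Thus $\theta_t(s)\leq1$ at some point $s\leq\exp(-cs_t^{-1/2})$. Since $\theta_t(0)=\pi/2$, we get $\max k_t\geq(\pi/2-1)\exp(cs_t^{-1/2})$. As $Q=gk_t-R_t$, property (iii) follows.

\step5 \emph{(Stability)} Let $\e$ be small. By Remark~\ref{rm:open} and by the continuous dependence of the equilibrium on the domain \cite[Lemma~3.6]{FJM}, $F_0^\e$ has a $C^3$-neighborhood with the following property. All smooth symmetric sets in it belong to $\K$, satisfy $\|R\|\leq(M+1)\e$, and have a rescaled height within $\e$ of that of $F_0^\e$. Any choice of sets from these neighborhoods satisfies \eqref{prepared}. If the conclusions failed for some such choice along a sequence $\e_n\to0$, Steps~1--4 would give a contradiction.
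\end{proof}

\section{Appendix}

The expansion of an Airy function at a corner is due to Williams \cite{Wi}, and is justified by the theory of Kondrat'ev \cite{Ko}. We need it uniformly in the angle, together with the sign of the $J$-integral of the leading term.

\begin{lemma}\label{lem:sector}
There are $\beta,C>0$ and continuous functions $\gamma:[0,\pi/2]\to[1/2,1]$ and $j:[0,\pi/2]\to(0,\infty)$ with the following properties. We have $\gamma(0)=1/2$ and $\gamma>1/2$ on $(0,\pi/2]$. For every $\vartheta\in[0,\pi/2]$ and $\Psi\in\mathcal S_\vartheta$ there is $c_\Psi\in[0,C]$ such that, for $\rho\leq1/4$ and with $\gamma=\gamma(\vartheta)$,
\[
|N_\Psi(\rho)-c_\Psi\rho^\gamma|\leq C\rho^{\gamma+2\beta},\qquad
|\I_\Psi(\rho)-j(\vartheta)c_\Psi^2\rho^{2\gamma-1}|\leq C\bigl(c_\Psi\rho^{2\beta}+\rho^{4\beta}\bigr)\rho^{2\gamma-1}.
\]
\end{lemma}

\begin{proof}
Let $\alpha:=\pi-\vartheta$, and measure the polar angle $\phi\in(-\alpha,\alpha)$ from the bisector of $A_\vartheta$. For $\gamma\neq0$, the even biharmonic functions of degree $1+\gamma$ are
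\[
r^{1+\gamma}\bigl(c_1\cos((1+\gamma)\phi)+c_2\cos((1-\gamma)\phi)\bigr).
\]
A nontrivial one has zero Cauchy data at $\phi=\pm\alpha$ if and only if $W(\gamma)/\gamma=0$, where
\[
W(\gamma):=\sin(2\alpha\gamma)+\gamma\sin2\alpha .
\]
The same criterion applies for $\gamma=0$, where the two solutions are $r\cos\phi$ and $r\phi\sin\phi$.

Let $\gamma_*:=3\pi/(4\alpha)$. On the imaginary axis, $W(\gamma)/\gamma\geq2\alpha-1>0$. On the line $\re\gamma=\gamma_*$ we have $\re W\leq-1$, because $\sin2\alpha\leq0$. In the strip between these lines there are no zeros with large imaginary part. Hence the number of zeros in the strip does not depend on $\alpha\in[\pi/2,\pi]$. For $\alpha=\pi$ there is exactly one, namely $1/2$. So there is always a single zero $\gamma(\vartheta)$, which is real, simple and continuous in $\vartheta$. Since $W(1/2)=\sin\alpha\,(1+\cos\alpha)$ and $W(1)=2\sin2\alpha$, it lies in $(1/2,1]$ for $\vartheta>0$. Set $2\beta:=\min_\vartheta(\gamma_*-\gamma)>0$. Let $\Psi_\vartheta$ be the corresponding homogeneous solution, normalized by $N_{\Psi_\vartheta}(1)=1$.

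Multiply $\Psi\in\mathcal S_\vartheta$ by a radial cut-off function which is equal to $1$ on $B_{3/4}$ and has compact support in $B_1$. By regularity up to the sides, the bilaplacian of the product is bounded in $L^2(A_\vartheta)$. It is supported away from the origin. Following \cite{Ko}, we take the Mellin transform and move the line of inversion from $\re\gamma=0$ to $\re\gamma=\gamma_*$. This gives
\[
\Psi=\pm c_\Psi\Psi_\vartheta+\Psi'\quad\text{in }B_{3/4},\qquad c_\Psi+\|r^{-\gamma_*}\nabla^2\Psi'\|_{L^2}\leq C .
\]
The constant is uniform in $\alpha$. Indeed, the angular problem is elliptic with parameter, depends continuously on $\alpha$ in a compact interval, and is invertible on both lines in the class of even functions. The two estimates follow from this decomposition and from \eqref{schauder} applied to $\Psi'$, with $j(\vartheta):=\I_{\Psi_\vartheta}(1)$.

The function $j$ is continuous, and $j(0)>0$ by Irwin's formula. For $\vartheta>0$, \eqref{Iprime} gives $(2\gamma-1)j=Q(1)\sin\vartheta$. On the sides, $\Delta\Psi_\vartheta=4\gamma c_2r^{\gamma-1}\cos((1-\gamma)\alpha)$. Here $c_2\neq0$, since a harmonic function with zero Cauchy data vanishes, and $0\leq(1-\gamma)\alpha<\pi/2$. Hence $Q(1)>0$ and $j(\vartheta)>0$.
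\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:local}}]
We use the following results from \cite[Theorems~3.2 and~3.8, Lemma~3.6]{FJM}. Let $G\subset\subset\Om$ be a smooth set, and let $\pa F_0$ be the normal graph over $\pa G$ of a function which is bounded in $H^3$ and small in $L^2$. Then \eqref{flow} has a unique solution for a time depending only on $G$ and on the $H^3$-bound. This solution is continuous with values in $C^{2,\alpha}$, $\alpha<1/2$, and smooth for positive times. Furthermore, on bounded sets of $C^{m,\alpha}$ the map from the graph function to $Q$ is Lipschitz from $C^{m,\alpha'}$ to $C^{m-1,\alpha'}$, for $\alpha'<\alpha$. Symmetry is preserved by uniqueness.

Suppose that on some time interval $\pa F_t$ is the normal graph of $f_t$ over a smooth curve $\pa G$. Let $\mathsf J_t$ be the length element, and set $q:=f+\frac12k_Gf^2$. Then \eqref{flow} reads $\pa_tq=\pa_\sigma(\mathsf J^{-1}\pa_\sigma R)$. On each component of $\pa G$, a suitable primitive $y$ of $q$ minus its mean therefore solves
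\[
\pa_ty+A(\sigma,q,\pa_\sigma q)\,\pa_\sigma^4y=B(\sigma,q,\pa_\sigma q,\pa_\sigma^2q)-\mathsf J^{-1}\pa_\sigma Q,
\]
with smooth functions $A>0$ and $B$. Assume that $f_t$ is bounded in $C^{m,\alpha}$ for some $m\geq2$. Since $\pa_tq$ is bounded in $H^{-2}$, interpolation shows that $f_t$ is H\"older continuous in time with values in $C^{m,\alpha'}$. Hence $Q$ is H\"older continuous in time with values in $C^{m-1,\alpha'}$. It follows that $\pa_\sigma^{m-2}y$ solves a linear parabolic equation with H\"older continuous coefficients and right-hand side. By the Schauder estimates \cite{So}, $f_t$ is bounded in $C^{m+1,\alpha''}$ for some $\alpha''>0$, provided that it is smooth at the initial time of the interval. By induction, a bound in $C^{2,\alpha}$ implies bounds of all orders.

This proves smoothness up to $t=0$. Now let $T<\infty$, and assume that $\pa F_t$ converges in $C^1$ to an embedded curve, with $k_t$ bounded in $C^{0,1/2}$. For $t$ close to $T$, the curves $\pa F_t$ are normal graphs over a fixed smooth curve, bounded in $C^{2,1/2}$. Hence they converge smoothly to the boundary of a smooth set $F_T$. We apply the existence result with $G=F_T$, starting from $F_t$ with $t$ close to $T$. This extends the solution beyond $T$, a contradiction.
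\end{proof}

\end{document}
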